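\documentclass[11pt]{amsart}
\usepackage{amsmath,amsthm,amssymb}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{defn}[thm]{Definition}
\newtheorem{ex}[thm]{Example}
\newcommand{\R}{\mathbb R}
\newcommand{\vol}{\operatorname{Vol}}
\newcommand{\Scal}{\operatorname{Scal}}
\newcommand{\Ric}{\operatorname{Ric}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\cA}{\mathcal A}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cL}{\mathcal L}
\newcommand{\cW}{\mathcal W}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Euclidean Balls under a Lower Bound on Scalar Curvature}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that a lower bound on scalar curvature, an upper bound on volume and a lower bound on distances force a closed manifold to be almost Euclidean at a definite scale. Suppose that $\Scal_M\ge-1$, that $\vol(M)\le V$, and that $M$ has a $1$-Lipschitz map of nonzero degree to a fixed manifold $N$. Then $M$ contains almost isometrically embedded copies of Euclidean balls, from which holes of small volume and small boundary area have been removed. Their radii are bounded below independently of $M$, and their union has volume at least $\vol(N)-\varepsilon$. The theorem holds in every dimension $n\ge3$. There is no spin condition, no isoperimetric or entropy bound, and no quantity is assumed to be small.
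\end{abstract}

\maketitle

\section{Introduction}

A compactness theory for Riemannian manifolds usually rests on one local fact: at some scale which does not depend on the manifold, a good part of the manifold looks like Euclidean space. For noncollapsed manifolds with Ricci curvature bounded below this is due to Cheeger and Colding \cite{CC}. Gromov \cite{Gromov} and Sormani \cite{Sormani} have asked for a compactness theory for manifolds with scalar curvature bounded below, with limits that are Euclidean at almost every point. Such manifolds can contain dense families of tunnels \cite{BDS} and drawstrings \cite{LNN,KX}, so one cannot expect to control their metric balls.

The positive results so far begin with a model space. Allen and Sormani \cite{AS}, and then Allen, Perales and Sormani \cite{APS}, showed that the conditions $g_j\ge(1-1/j)g_0$ and $\vol(g_j)\to\vol(g_0)$ lead to intrinsic flat convergence to $g_0$, given an upper bound on the metrics or on the diameters. Mazurowski and Yao \cite{MY} proved in dimension three that such a limit inherits a lower bound on scalar curvature. This has been extended to volume preserving intrinsic flat convergence to a smooth limit \cite{IF3,ICS}. Dong and Song \cite{DS} proved that a three-manifold of nonnegative scalar curvature and small mass is close to Euclidean space once a set of small boundary area is removed, and Wang and Zhang \cite{WZ} have extended their theorem to all dimensions. Lee, Naber and Neumayer \cite{LNN} obtained closeness to Euclidean space when the entropy is almost Euclidean. In each of these works the volume, the mass or the entropy is assumed to be nearly that of the model.

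Here we find Euclidean regions when no model is given and the volume is merely bounded. Three examples guide the statement. Example~\ref{ex:collapse} shows that some lower bound on size is needed, and we use a lower bound on distances, as in \cite{AS}. Example~\ref{ex:holes} shows that the regions must be allowed to have holes. Example~\ref{ex:branch} shows that even coordinates with vanishing Hessian need not be injective on any useful set.

\begin{defn}
An open set $U\subset(M^n,g)$ is an \emph{$\varepsilon$-Euclidean ball of radius $r$} if there is a smooth embedding $\pi:U\to B_r\subset\R^n$ such that
\begin{gather*}
(1+\varepsilon)^{-2}g\le\pi^*g_{\R^n}\le(1+\varepsilon)^2g\quad\text{at every point of }U,\\
|B_r\setminus\pi(U)|\le\varepsilon r^n,\qquad
\mathcal H^{n-1}\big(B_r\cap\partial\,\pi(U)\big)\le\varepsilon r^{n-1}.
\end{gather*}
\end{defn}

The last condition carries the geometry. It implies that, apart from a fraction $C(n)\varepsilon$ of the pairs of points of $B_r$, the segment joining the pair lies in $\pi(U)$. For such pairs the length distance of $U$ is Euclidean up to a factor $1+\varepsilon$.

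Throughout, $n\ge3$, and closed manifolds are connected and oriented. In the setting of \cite{AS} our result reads as follows.

\begin{thm}\label{thm:fixed}
Let $g_0$ and $g_j$ be smooth metrics on a closed manifold $M^n$ with
\[
g_j\ge(1-1/j)g_0,\qquad\vol(M,g_j)\le V,\qquad\Scal_{g_j}\ge-1 .
\]
For every $\varepsilon>0$ there is $r_0>0$ such that, for all large $j$, the manifold $(M,g_j)$ contains at most $1/r_0$ $\varepsilon$-Euclidean balls of radii at least $r_0$ whose union has volume at least $\vol(M,g_0)-\varepsilon$.
\end{thm}

The metrics $g_j$ need not be close to $g_0$, and the charts are not those of $g_0$. The theorem is a special case of the following one, in which the topology may vary.

\begin{thm}\label{thm:main}
Let $N^n$ be a closed Riemannian manifold and let $V,\varepsilon>0$. There is $r_0=r_0(N,V,\varepsilon)>0$ with the following property. Suppose that $(M^n,g)$ is closed,
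\[
\Scal_g\ge-1,\qquad\vol(M)\le V,
\]
and there is a $1$-Lipschitz map $M\to N$ of nonzero degree. Then:
\begin{enumerate}
\item for every $r\le r_0$, $M$ contains an $\varepsilon$-Euclidean ball of radius $r$;
\item there are at most $1/r_0$ $\varepsilon$-Euclidean balls in $M$, of radii at least $r_0$, whose union has volume at least $\vol(N)-\varepsilon$.
\end{enumerate}
\end{thm}

The volume in (2) is sharp, as one sees by taking $M=N$. Part (1) gives Euclidean blow-ups at every rate.

\begin{cor}\label{cor:blowup}
Let $(M_j,g_j)$ satisfy the hypotheses of Theorem~\ref{thm:main} with the same $N$ and $V$, and let $\lambda_j\to\infty$. Then open subsets of $(M_j,\lambda_j^2g_j)$ embed into balls $B_{R_j}\subset\R^n$, with $R_j\to\infty$, so that the metric tensors converge uniformly to the Euclidean one and the volume and boundary area of the omitted sets tend to zero.
\end{cor}

We do not identify an intrinsic flat limit, and we make no claim about the rest of $M$. The radius $r_0$ is obtained by contradiction and is not effective. We do not know whether it can be taken independent of $V$.

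The proof enlarges the metric by passing to graphs of prescribed mean curvature. The underlying identity goes back to Schoen and Yau \cite{SY}. The idea of treating the coordinates of a map one at a time, in repeated passes, is from \cite{OAI}; see \cite{WaZhu} for a related use of weighted graphs. Minimal graphs were used to control Hessians in \cite{WZ}. These tools lead to local coordinates with an $L^2$ Hessian bound on a set of definite volume. The main new step is to separate that set into single sheets. We first deform $M$ so that as much of it as possible can be given very large weighted scalar curvature. What remains then satisfies a Hessian estimate for \emph{every} Poisson equation with bounded data, at every small scale. This estimate rules out branching, by an argument modeled on Nelson's analytic vectors \cite{Nelson}.

In Section~\ref{sec:review} we recall weighted scalar curvature and the graph identity, and state the two geometric theorems we quote: the cube inequality, in the form given in the preprint of Bi and Zhu \cite{BZ}, and the Michael--Simon inequality. Section~\ref{sec:examples} contains the examples. In Section~\ref{sec:proof} we prove the theorems. The Hessian estimate is Proposition~\ref{prop:hessian} and the separation of sheets is Proposition~\ref{prop:double}.

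\section{Review}\label{sec:review}

\subsection{Weighted Scalar Curvature}

For a metric $h$ and a smooth function $f$ put
\[
d\mu=e^{-f}dV_h,\qquad \Delta_f=\Delta-\la\nabla f,\nabla\cdot\ra,\qquad
S(h,f)=\Scal_h+2\Delta f-|\nabla f|^2 .
\]
If $\chi>0$ is smooth and $0<\theta\le1$, then
\begin{equation}\label{eq:reweight}
S(h,f-2\theta\log\chi)=S(h,f)-4\theta\frac{\Delta_f\chi}{\chi}+4\theta(1-\theta)|\nabla\log\chi|^2 .
\end{equation}

\subsection{The Cube Inequality and the Michael--Simon Inequality}

We use Gromov's cube inequality in the following form.

\begin{thm}[{\cite[Theorem B]{BZ}}]\label{thm:cube}
Let $(X^n,h)$ be compact and oriented, with a smooth map $(X,\partial X)\to([-1,1]^n,\partial[-1,1]^n)$ of nonzero degree. Let $d_1,\dots,d_n$ be the distances between the preimages of opposite faces. If $S(h,f)\ge s$ on $X$, then $s\le8\pi^2\sum d_a^{-2}$.
\end{thm}

This is the case of the cited theorem in which the base is a point and $\lambda=-1$. The curvature used there is then $\Scal_h+2\Delta f-\frac n{n+1}|\nabla f|^2\ge S(h,f)$.

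Let $(M,h)$ be closed, $\Phi:M\to\R^n$ smooth and $\Omega\subset M$ open. We say that $(\Phi,\Omega)$ has \emph{size $\rho$} if $|\nabla\Phi^a|_h\le1$ for each $a$, the set $\Phi(\partial\Omega)$ misses $[-\rho,\rho]^n$, and $\deg(\Phi,\Omega,0)\ne0$.

\begin{lem}\label{lem:test}
If $(\Phi,\Omega)$ has size $\rho$ and $I\subset[-\rho,\rho]^n$ is an open unit cube, then for any $f$ there is $w\in C_c^\infty(\Omega\cap\Phi^{-1}(I))$ with
\[
\int w^2d\mu=1,\qquad\int\big(4|\nabla w|^2+S(h,f)w^2\big)d\mu\le32\pi^2n+2 .
\]
\end{lem}

\begin{proof}
Choose a compact smooth domain $X\subset\Omega\cap\Phi^{-1}(I)$ whose interior contains the preimage in $\Omega$ of the closed concentric cube of side $1/2$. Put $s=32\pi^2n+1$. If the lemma fails, the first Dirichlet eigenvalue of $-4\Delta_f+S$ on $X$ exceeds $s$. So the solution of $-4\Delta_f\chi+S\chi=s\chi$ with boundary value $1$ is positive, and $S(h,f-2\log\chi)=s$. Truncating the coordinates of $\Phi$ smoothly gives a map as in Theorem~\ref{thm:cube} with all $d_a\ge1/2$. This is a contradiction.
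\end{proof}

Michael and Simon \cite{MS} proved that on an $n$-dimensional submanifold of any Euclidean space, with mean curvature vector $\mathbf H$, every compactly supported $C^1$ function $p\ge0$ satisfies $\|p\|_{n/(n-1)}\le C(n)\int(|\nabla p|+|\mathbf H|p)$. If $\int p=1$, Jensen's inequality turns this into
\begin{equation}\label{eq:MS}
\int p\log p\le n\log\Big(C(n)\int(|\nabla p|+|\mathbf H|p)\Big).
\end{equation}

\subsection{Graphs of Prescribed Mean Curvature}

Given $(h,f)$ and a smooth function $u$, set
\begin{gather*}
W=\sqrt{1+|\nabla u|^2},\qquad Z=\nabla u/W,\qquad H(u)=\operatorname{div}Z-\la\nabla f,Z\ra,\\
\tilde h=h+du^2,\qquad\tilde f=f+\log W,\qquad A=\nabla^2u/W,\qquad
P=|A|_{\tilde h}^2+|d\log W|^2_{\tilde h}.
\end{gather*}
Thus $\tilde h$ and $A$ are the fundamental forms of the graph of $u$, and the pairs $(h,f)$ and $(\tilde h,\tilde f)$ have the same measure $\mu$.

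\begin{lem}\label{lem:graph}
With $H=H(u)$ we have
\begin{equation}\label{eq:graph}
S(\tilde h,\tilde f)=S(h,f)+P+H^2+2\la Z,\nabla H\ra .
\end{equation}
Moreover, for every smooth function $v$,
\begin{equation}\label{eq:hess}
|\tilde\nabla^2v|_{\tilde h}\le|\nabla^2v|_h+|\nabla v|_h\sqrt P,\qquad
|\tilde\nabla^2u|_{\tilde h}\le\sqrt P,
\end{equation}
and $|d\log W|_{\tilde h}\le\min(1,|\nabla u|_h)\sqrt P$.
\end{lem}

\begin{proof}
Let $\nu=(-Z,1/W)$ be the unit normal of the graph in $M\times\R$, and let $\Ric_f=\Ric+\nabla^2f$. The Gauss equation and the formula for the Laplacian of a restriction give
\[
S(\tilde h,f)=S(h,f)-2\Ric_f(\nu,\nu)-|A|^2+H^2 .
\]
The vertical translates of the graph have normal speed $1/W$ and weighted mean curvature $-H$. The variation formula for weighted mean curvature therefore gives
\begin{equation}\label{eq:jacobi}
-W\tilde\Delta_f(1/W)=|A|^2+\Ric_f(\nu,\nu)+\la Z,\nabla H\ra .
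\end{equation}
Now apply \eqref{eq:reweight} with $\chi=1/W$ and $\theta=1/2$ to obtain \eqref{eq:graph}. The remaining bounds follow from $\tilde\nabla^2v=\nabla^2v-\la Z,\nabla v\ra A$, from $d\log W=A(Z,\cdot)$, and from $|Z|_{\tilde h}=|\nabla u|_h$.
\end{proof}

\begin{lem}\label{lem:exist}
Let $M$ be closed, and let $\beta_1,\beta_2$ be smooth on $M\times\R$ with $\partial_u\beta_1\ge c>0$ and $\partial_u\beta_2\ge0$. Then
\[
H(u)=\beta_1(x,u)+\beta_2(x,u)/W
\]
has a smooth solution. It lies below every smooth function that satisfies this relation with $\le$, and above every one that satisfies it with $\ge$.
\end{lem}

\begin{proof}
For the comparison, evaluate at an extremum of the difference, where the gradients agree. Comparison with constants bounds $|u|$. At a maximum of $W$, \eqref{eq:jacobi} gives $\la Z,\nabla H\ra\le C$, while the equation gives $\la Z,\nabla H\ra\ge c|\nabla u|^2/W-C$. So $W$ is bounded, and the higher estimates are standard \cite[Chapters 6 and 13]{GT}. These bounds are uniform along the linear homotopy to the equation $H(u)=cu$, and the linearizations are invertible by the maximum principle. The continuity method applies.
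\end{proof}

\subsection{Limits along an Ultrafilter}

To avoid repeated passage to subsequences we fix a nonprincipal ultrafilter $\omega$ on $\mathbb N$. In Section~\ref{sec:proof}, statements about a sequence are meant for $\omega$-almost every $j$, and all limits in $j$ are taken along $\omega$. A sequence of sets is \emph{null} if their volumes tend to $0$. The usual diagonal argument is available for $\omega$. Given Hilbert spaces $L_j$, the bounded sequences $v_j\in L_j$, modulo those whose norms tend to $0$, form a Hilbert space with inner product $\lim\la v_j,v_j'\ra$. This is the \emph{ultraproduct} of the $L_j$, and we write $[v]$ for the class of a sequence.

\section{Examples}\label{sec:examples}

\subsection{Without a Lower Bound on Distances}

\begin{ex}\label{ex:collapse}
Let $M_j$ be the product of a round $(n-1)$-sphere of area $j^{-2}$ and a circle of length $j^2$. It has volume $1$ and positive scalar curvature. For $\varepsilon<\varepsilon(n)$, fixed $r$ and large $j$, it contains no $\varepsilon$-Euclidean ball of radius $r$.
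\end{ex}

\begin{proof}
Two spherical slices can be chosen to divide such a ball into halves of equal volume. In the chart, one half has volume close to $|B_r|/2$ and perimeter in $B_r$ at most $\varepsilon r^{n-1}+Cj^{-2}$. This contradicts the relative isoperimetric inequality.
\end{proof}

\subsection{Holes Cannot Be Avoided}

\begin{ex}\label{ex:holes}
Choose very small disjoint balls about the points of a $1/j$-net in the unit three-sphere. Inside each, attach a short handle of positive scalar curvature and very small volume, as in \cite{BDS}. The resulting manifolds satisfy the hypotheses of Theorem~\ref{thm:main}. For fixed $r$ and large $j$, no $\varepsilon$-Euclidean ball of radius $r$ has $\pi(U)=B_r$.
\end{ex}

\begin{proof}
Collapsing the small balls gives a $2$-Lipschitz map of degree one to the unit sphere, so we may take $N$ to be the sphere of radius $1/2$. If $\pi(U)=B_r$, then $U$ is simply connected and contains a metric ball of radius $r/(1+\varepsilon)$. For large $j$ that ball contains a noncontractible loop.
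\end{proof}

\subsection{Sheets Which Cannot Be Separated}

\begin{ex}\label{ex:branch}
For even $j$, divide the unit square torus into $j^2$ equal squares, and take a double cover branched at their centers. Let $M_j$ be its product with a flat $(n-2)$-torus, and let $\pi:M_j\to\mathbb T^n$ be the projection. Off the branch set $\pi$ is a local isometry, so its Hessian vanishes. Yet any open set $U$ on which $\pi$ is injective has $\mathcal H^{n-1}(\partial U)\ge j\vol(U)/8$.
\end{ex}

\begin{proof}
Each square is foliated by concentric square loops, and the preimage of each loop is a single loop of length at most $8/j$. If a lifted loop meets $U$, it also meets $\partial U$. Integrate over the space of loops.
\end{proof}

These cone singularities have negative curvature. In a general manifold, however, the branching could take place inside the holes, whose geometry we do not control. This is what has to be excluded.

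\section{Proof of the Main Theorem}\label{sec:proof}

Most of this section is devoted to the following local statement.

\begin{thm}\label{thm:local}
There is $c(n)>0$, and for all $V,\varepsilon>0$ there is $r_0>0$, such that the following holds. Let $(M^n,g)$ be closed, with $\Scal\ge-1$ and $\vol(M)\le V$, and let $(\Phi,\Omega)$ have size $14$. Then for each $r\le r_0$ the $1$-neighborhood of $\Omega$ contains disjoint $\varepsilon$-Euclidean balls of radius $r$ and of total volume at least $c(n)$.
\end{thm}

\subsection{From Nonzero Degree to an Integral Bound}\label{sub:passes}

In this subsection constants depend only on $n$ unless indicated. Let $(M,h,f)$ be closed, with no curvature assumption, and let $(\Phi,\Omega)$ have size $\rho\ge14$.

We first stretch one coordinate $\Phi^a$. Let $\beta$ solve $\beta'=2^{-3/2}+m(\beta)$ with $\beta(0)=0$. Here $m$ is smooth, even and bounded, $0\le m(t)\le t^2/2$, and $m(t)=t^2/2$ for $|t|\le\sup|H(\Phi^a)|$. Since $\int_0^\infty(2^{-3/2}+t^2/2)^{-1}dt<4$, we have $\beta(4)\ge\sup|H(\Phi^a)|$. Lemma~\ref{lem:exist} gives $u$ with
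\[
H(u)=\beta(u-\Phi^a),\qquad|u-\Phi^a|\le4 .
\]
Put $q=\la Z,\nabla u-\nabla\Phi^a\ra\ge-1$. Then $H^2+2\la Z,\nabla H\ra=\beta^2+2\beta'q\ge q/\sqrt2$. Convexity of $\sqrt{1+t^2}$ gives
\[
q\ge\frac{|\nabla u|(|\nabla u|-1)}{W}\ge W-\sqrt2\ge\sqrt2\log(W/\sqrt2).
\]
So $\gamma=q/\sqrt2-\log(W/\sqrt2)$ is nonnegative. It vanishes only when $du=d\Phi^a$ is a unit covector, and it tends to infinity with $|\nabla u|$. By \eqref{eq:graph},
\[
S(\tilde h,\tilde f)\ge S(h,f)+P+\gamma+\log(W/\sqrt2).
\]
A \emph{step} replaces $(h,f,\Phi^a)$ by $(\tilde h,\tilde f,(\Phi^a+u)/\sqrt2)$. All coordinates remain $1$-Lipschitz, because $(d\Phi^a+du)^2/2\le(d\Phi^a)^2+du^2\le\tilde h$. A \emph{pass} consists of $n$ steps, one for each $a$, with functions $u_1,\dots,u_n$.

Suppose that all $n$ values of $\gamma$ in a pass vanish at a point. Then $du_a$ has norm $1$ for $h+\sum_{b<a}du_b^2$ and norm at most $1$ for $h$, so the $du_a$ are $h$-orthonormal. By compactness there is $\gamma_0>0$ such that
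\begin{equation}\label{eq:tight}
\textstyle\sum\gamma\le\gamma_0\quad\Longrightarrow\quad\sum_adu_a^2\ge h/2,
\end{equation}
where $h$ is the metric at the start of the pass. Where $\sum\gamma\le\gamma_0$ we call the pass \emph{tight}.

After $k$ passes we have $(h_k,f_k,\Phi_k)$ with $f_k=f+\log J$, where $J=dV_{h_k}/dV_h$ is the product of all the $W$. Let $Q_k$ and $\Gamma$ be the sums of all the $P$ and all the $\gamma$. Then
\begin{equation}\label{eq:passes}
S(h_k,f_k)\ge S(h,f)+Q_k+\Gamma+\log(2^{-nk/2}J).
\end{equation}
Summing a geometric series gives $|2^{-k/2}\Phi_k^a-\Phi^a|\le7$. So $(\Phi_k,\Omega)$ has size $2^{k/2}(\rho-7)$.

At any point at most $\Gamma/\gamma_0$ passes fail to be tight. Hence, for $l\le k$,
\begin{equation}\label{eq:growth}
h_l\le\min\big(1,(2/3)^{k-l-\Gamma/\gamma_0}\big)h_k .
\end{equation}
By the Cauchy--Schwarz inequality, $|d\log J|^2_{h_k}\le C(1+\Gamma)Q_k$, with $C$ independent of $k$. Fix $\alpha=\alpha(n)\in(0,1]$ so that
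\begin{equation}\label{eq:alpha}
\alpha|d\log J|_{h_k}\le(1+\Gamma+Q_k)/2,
\end{equation}
and define
\[
S^*(h,f)=S(h,f)-\alpha|\nabla f|_h .
\]

\begin{prop}\label{prop:integral}
If $(\Phi,\Omega)$ has size $\rho\ge14$, then $\int_\Omega e^{-S^*(h,f)}dV_h\ge c_1\rho^n$, where $c_1=c_1(n)>0$.
\end{prop}

\begin{proof}
Embed $(M,h)$ isometrically in a Euclidean space, with second fundamental form bounded by $C_M$. Adding the $nk$ graph functions as further coordinates embeds $(M,h_k)$ isometrically. The normals of the successive graphs are mutually orthogonal, so
\[
|\mathbf H|\le\sqrt{nQ_k}+C_M\tr_{h_k}h .
\]
Take $k$ large, depending on $C_M$. Where $\Gamma\le k\gamma_0/2$, the last term is at most $1$ by \eqref{eq:growth}. Elsewhere it is at most $nC_M\le\Gamma$. Thus $|\mathbf H|\le C(1+\Gamma+Q_k)$ with $C=C(n)$.

Apply Lemma~\ref{lem:test} to $(h_k,f_k,\Phi_k)$ and a unit cube $I$. Put $p=w^2e^{-f_k}$, a probability density for $dV_{h_k}$, and
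\[
G=1+\int\Big(4|dw|^2_{h_k}+(Q_k+\Gamma+\alpha|\nabla f|_h)w^2\Big)d\mu .
\]
By \eqref{eq:MS} and \eqref{eq:alpha}, $\int p\log p\,dV_{h_k}\le n\log(CG)\le G+C$. By \eqref{eq:passes} and the choice of $w$,
\[
G+\int\big(S^*(h,f)+\log(2^{-nk/2}J)\big)p\,dV_{h_k}\le C .
\]
Combining these and using Jensen's inequality gives
\[
C\ge\int\log\big(e^{S^*}2^{-nk/2}Jp\big)\,p\,dV_{h_k}
\ge-\log\Big(2^{nk/2}\int_{\Omega\cap\Phi_k^{-1}(I)}e^{-S^*}dV_h\Big).
\]
There are at least $2^{nk/2}(\rho/2)^n$ disjoint choices of $I$. Sum over them.
\end{proof}

\subsection{From the Integral Bound to a Hessian Estimate}

To prove Theorem~\ref{thm:local} it suffices to take a sequence $(M_j,g_j,\Phi_j,\Omega_j)$ satisfying its hypotheses, together with radii $r_j\to0$, and to prove the conclusion for $\omega$-almost every $j$. We fix such a sequence and usually omit the index $j$. After a smooth truncation we may assume $|\Phi^a|\le20$. The symbols $\vol$ and $dV$ refer to $g$, and we write $\{t\}_{01}=\max(0,\min(t,1))$.

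Choose $\Gamma_0$, and then $k\ge2$, depending only on $n$ and $V$, so that
\[
Ve^{3-\Gamma_0/2}\le c_1/4,\qquad e^3V\Gamma_0/(\gamma_0k)\le c_1/4 .
\]
Perform $k$ passes starting from $(g,0,\Phi)$. The resulting $h_k,f_k,Q_k,\Gamma$ are fixed from now on. By the pigeonhole principle, one of the passes is tight on all of $\{\Gamma\le\Gamma_0\}$ except for a set of volume at most $V\Gamma_0/(\gamma_0k)$. Let
\[
\pi:M\to\R^n
\]
consist of the $n$ graph functions of that pass. Let $T$ be the part of $\Omega\cap\{\Gamma\le\Gamma_0\}$ where that pass is tight. The maps $\pi$ are uniformly bounded. On $T$ we have $\pi^*g_{\R^n}\ge g/2$ and $h_k\le C(n,V)g$.

For any metric $h\ge h_k$ and any $f$, put
\[
\ell=\log(dV_h/dV),\qquad\sigma(h,f)=S^*(h,f)-\ell+\log2^{nk/2}.
\]
Proposition~\ref{prop:integral}, applied to $\Phi_k$, gives $\int_\Omega e^{-\sigma}dV\ge c_1$. By the choice of $\Gamma_0$ and $k$,
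\begin{equation}\label{eq:T}
\sigma\ge-3+\Gamma/2\quad\Longrightarrow\quad\int_Te^{-\sigma}dV\ge c_1/2 .
\end{equation}

\begin{defn}
A \emph{deformation} $\cD$ is a sequence of smooth triples $(h,f,Q)$ with $Q\ge0$ and $h=g+\sum du_i^2$. The number of functions $u_i$ is independent of $j$. The first $nk$ of them are those of the passes, and the others tend to $0$ uniformly. For some $\tau\in[2,3)$ and $C$ independent of $j$ we require
\begin{gather}
\sigma(h,f)\ge-\tau+\Gamma/2+Q,\label{eq:D1}\\
\textstyle|\nabla f|^2+|\nabla\ell|^2+\sum|\nabla^2u_i|^2\le C(1+Q).\label{eq:D2}
\end{gather}
Norms and derivatives are those of $h$. A sequence of Lipschitz functions $w:M\to[0,1]$ is \emph{tame} for $\cD$ if $\int(|\nabla w|^2+Qw^2)dV$ is bounded.
\end{defn}

By \eqref{eq:hess}, \eqref{eq:passes} and \eqref{eq:alpha}, the triple $\cD_0=(h_k,f_k,Q_k/2)$ is a deformation with $\tau=2$. The operator $\Delta_\ell$ is symmetric for $dV$. Integrating by parts, and using \eqref{eq:D2} and $|\nabla u_i|\le1$, we find for tame $w$ that
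\begin{equation}\label{eq:smallslope}
\int w^2|\nabla u_i|^2dV\le C\sup|u_i|\to0\qquad(i>nk).
\end{equation}

The next lemma says that no deformation can make $Q$ large on all of $T$.

\begin{lem}\label{lem:survive}
Every deformation has a tame $w$ with $\lim\vol(T\cap\{w=1\})\ge c_2$, where $c_2=e^{-3}c_1/4$.
\end{lem}

\begin{proof}
For a constant $\Lambda>0$ solve $-\Delta_\ell\chi+Q\chi=\Lambda(1-\chi)$. Then $0<\chi\le1$ and $\int(|\nabla\chi|^2+Q\chi^2)dV\le\Lambda V$. By \eqref{eq:reweight} and \eqref{eq:D2}, for $\theta\le1/2$,
\begin{align*}
&\sigma(h,f-2\theta\log\chi)-\sigma(h,f)\\
&\quad\ge4\theta\Big(\Lambda\frac{1-\chi}\chi-Q+\tfrac12|\nabla\log\chi|^2-\big(1+|\nabla f-\nabla\ell|\big)|\nabla\log\chi|\Big)\\
&\quad\ge4\theta\Lambda\frac{1-\chi}{\chi}-C\theta(1+Q),
\end{align*}
with $C$ independent of $\Lambda$. Fix $\theta$ with $C\theta\le3-\tau$. The new $\sigma$ is at least $-3+\Gamma/2$ everywhere, and at least $-3+4\theta\Lambda$ on $\{\chi\le1/2\}$. For large $\Lambda$, \eqref{eq:T} gives $e^3\vol(T\cap\{\chi>1/2\})\ge c_1/4$. Take $w=\{2\chi\}_{01}$.
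\end{proof}

On the other hand, the Hessian of any function with small mean curvature can be added to $Q$.

\begin{lem}\label{lem:add}
Let $\cD$ be a deformation and put $\kappa=(3-\tau)/4$. Suppose that $u$ is smooth,
\begin{equation}\label{eq:admissible}
\sup|u|\to0,\qquad W|H(u)-u|\le\kappa\sqrt{1+Q}.
\end{equation}
Then there is a deformation $\tilde\cD$ with metric $h+du^2$ and the following property. If $\tilde w$ is tame for $\tilde\cD$, there is $w$, tame for $\cD$, such that $w=0$ where $|\nabla u|>1$, the integral $\int w^2|\nabla^2u|^2dV$ is bounded, and $\{\tilde w=1\}\setminus\{w=1\}$ is null.
\end{lem}

\begin{proof}
Write $H=u+e/W$. Since $H$ is the $\mu$-divergence of $Z$, for any smooth $\xi$ we have
\[
\int2\la Z,\nabla(e/W)\ra\xi^2d\mu=-\int\frac{2e}W\big(H\xi^2+2\xi\,d\xi(Z)\big)d\mu .
\]
Now $H^2-2He/W\ge-e^2$ and $|d\xi(Z)|\le W|d\xi|_{\tilde h}$. So \eqref{eq:graph} gives
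\[
\int\big(4\kappa|d\xi|_{\tilde h}^2+S(\tilde h,\tilde f)\xi^2\big)d\mu\ge\int S'\xi^2d\mu,
\]
where $S'=S(h,f)+P+2|\nabla u|^2/W-2\kappa(1+Q)$. Let $\chi>0$ be the first eigenfunction of $-4\kappa\tilde\Delta_{\tilde f}+S(\tilde h,\tilde f)-S'$, and put $\hat f=\tilde f-2\kappa\log\chi$. By \eqref{eq:reweight},
\[
S(\tilde h,\hat f)\ge S'+2\kappa|d\log\chi|^2_{\tilde h}.
\]
By Lemma~\ref{lem:graph}, $|d\log W|_{\tilde h}+\log W\le P/2+2|\nabla u|^2/W$. Therefore
\[
\sigma(\tilde h,\hat f)\ge\sigma(h,f)+P/2+\kappa|d\log\chi|^2_{\tilde h}-2\kappa(1+Q)-\kappa .
\]
So \eqref{eq:D1} holds for $\tilde\cD=(\tilde h,\hat f,\tilde Q)$, where
\[
\tilde Q=(Q+P)/2+\kappa|d\log\chi|_{\tilde h}^2,\qquad\tilde\tau=\tau+3\kappa<3 .
\]
Condition \eqref{eq:D2} follows from \eqref{eq:hess}.

Given $\tilde w$, take $w=\tilde w\,\zeta(W)$, where the cutoff $\zeta$ equals $1$ near $1$ and vanishes on $[\sqrt2,\infty)$. The required bounds follow from $Q+P\le2\tilde Q$. Finally, \eqref{eq:smallslope} for $\tilde\cD$ says that $\int\tilde w^2(1-W^{-2})dV\to0$. So $\{\tilde w=1\}\setminus\{w=1\}$ is null.
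\end{proof}

We now choose a deformation for which the tame region is almost as small as possible.

\begin{prop}\label{prop:hessian}
There is $C_0$ such that for every $\eta>0$ there are a deformation $(h,f,Q)$ and a tame $\varphi$ with the following properties. Here $X=\{\varphi>0\}$.
\begin{enumerate}
\item[(a)] $X$ lies in the $1$-neighborhood of $\Omega$. On $\overline X$ the tensors $g$, $h$ and $\pi^*g_{\R^n}$ are comparable, with constants depending only on $n$ and $V$. The integral $\int_X(1+Q+|\nabla\varphi|^2)dV$ is bounded, and $\vol\{0<\varphi<1\}\le\eta$.
\item[(b)] For any sequence of Borel sets $E\subset\R^n$,
\[
\lim\vol\big(\{\varphi=1\}\setminus\pi^{-1}(E)\big)\ge c_2/2-C_0\lim|E|^{1/n}.
\]
\item[(c)] For every $u$ satisfying \eqref{eq:admissible} there is a Lipschitz $w:M\to[0,1]$, vanishing where $|\nabla u|>1$, such that $\int(|\nabla w|^2+w^2|\nabla^2u|^2)dV$ is bounded and $\lim\vol(X\setminus\{w=1\})\le2\eta$.
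\end{enumerate}
\end{prop}

\begin{proof}
Consider the deformations obtained from $\cD_0$ by finitely many applications of Lemma~\ref{lem:add}. For each of them put
\[
\mathfrak m(\cD)=\sup\{\lim\vol\{w=1\}:w\text{ tame for }\cD\},
\]
and let $\mathfrak m_*$ be the infimum of these numbers. Choose $\cD$ with $\mathfrak m(\cD)\le\mathfrak m_*+\eta$, and let $w_1$ be given by Lemma~\ref{lem:survive}.

The function $\Theta=e^{-\ell}\det\la d\pi^a,d\pi^b\ra_h$ takes values in $[0,1]$, and $|\nabla\Theta|^2\le C(1+Q)$. Since $g\le h$ and $\pi^*g_{\R^n}\le h$, the three tensors are comparable wherever $\Theta$ is bounded below. By \eqref{eq:smallslope}, $h\le2h_k$ on $\{w_1=1\}$ outside a null set. So $\Theta\ge2\theta_0$ on $T\cap\{w_1=1\}$ outside a null set, for some $\theta_0=\theta_0(n,V)>0$. Put
\[
\varphi_1=\min\big(w_1,\{\Theta/\theta_0-1\}_{01},\{1-d_g(\cdot,\Omega)\}_{01}\big).
\]
This is tame. Take an even integer $L\ge2V/\eta$. Choose $t\in[\frac12,1-\frac1L]$ with $\vol\{t<\varphi_1<t+\frac1L\}\le\eta$, and let $\varphi=\{L(\varphi_1-t)\}_{01}$. As $\varphi_1>1/2$ on $X$, (a) follows.

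For (c), form $\tilde\cD$ and take a tame $\tilde w$ with $\lim\vol\{\tilde w=1\}\ge\mathfrak m_*-\eta$. Let $w$ be given by Lemma~\ref{lem:add}. The function $\max(w,\{2\varphi_1\}_{01})$ is tame for $\cD$ and equals $1$ on $X\cup\{w=1\}$. So
\[
\lim\vol(X\setminus\{w=1\})\le\mathfrak m(\cD)-(\mathfrak m_*-\eta)\le2\eta .
\]

For (b), fix, independently of $\eta$, a $\cD_0$-tame $w_0$ with $\lim\vol\{w_0=1\}\ge\mathfrak m(\cD_0)-c_2/2$. By repeated use of Lemma~\ref{lem:add}, some $\cD_0$-tame function equals $1$ on $\{w_1=1\}$ outside a null set. Taking its maximum with $w_0$ shows that
\[
\lim\vol\big(T\cap\{w_1=1\}\cap\{w_0=1\}\big)\ge c_2/2 .
\]
Let $\varphi_0$ be built from $\cD_0$ and $w_0$ as $\varphi_1$ was built from $\cD$ and $w_1$. The function $y\mapsto\sum_{\pi(x)=y}\varphi_0(x)$ is bounded in $W^{1,1}(\R^n)$, hence in $L^{n/(n-1)}$. By H\"older's inequality the part of $T\cap\{w_0=1\}$ lying over $E$ has volume at most $C_0|E|^{1/n}+o(1)$.
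\end{proof}

\subsection{From the Hessian Estimate to Separation of Sheets}

Fix $\eta$, the objects of Proposition~\ref{prop:hessian}, and a sequence $s_j\to0$. Near $\overline X$ the map $\pi$ is a local diffeomorphism. We use it to pull back the coordinate derivatives $\partial_a$ and the Lebesgue measure, written $dy$ or $|\cdot|$. By \eqref{eq:D2}, the Christoffel symbols of $h$ in these coordinates, and the first derivatives of the coefficients of $h$ and $g$, are at most $C\sqrt{1+Q}$. Write
\[
X_B=X\cap\pi^{-1}(B),\qquad\pi_*e(y)=\sum_{x\in X,\ \pi(x)=y}e(x).
\]
Let $Y\subset\R^n$ be the set of $y$ such that every ball $B$ centered at $y$ satisfies
\begin{equation}\label{eq:Y}
\int_{X_B}(1+Q+|\nabla\varphi|^2)dy\le\Lambda_1|B|,\qquad|X_B\cap\{\varphi<1\}|\le|B|/2 .
\end{equation}
By the maximal inequality we can fix $\Lambda_1$ so that $|\R^n\setminus Y|\le C(n,V)\eta$.

\begin{defn}
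A ball $B\subset\R^n$ of radius $\rho$ is \emph{$\delta$-split} if there are locally Lipschitz functions $e_1,\dots,e_m\ge0$ on $\pi^{-1}(B)$, where $m\ge0$, with $\sum e_l\le\varphi$ and
\[
\int_{X_B}\Big(\varphi-\sum e_l^2+\rho^2\sum|\partial e_l|^2\Big)dy+\sum\int_B|\pi_*e_l-1|\,dy\le\delta|B| .
\]
\end{defn}

If $y\in Y$, then for each fixed $j$ and $\delta$ all sufficiently small balls about $y$ are $\delta$-split. Indeed $\overline X\cap\pi^{-1}(y)$ is finite, and by \eqref{eq:Y} the value of $\varphi$ at each of its points is $0$ or $1$. Take the $e_l$ to be the restrictions of $\varphi$ to the sheets through the points with $\varphi=1$. Our task is to carry this up to the scale $s_j$.

We test a ball by solving Poisson equations over it. Fix $\psi\in C_c^\infty(B_{1/3})$ with $0\le\psi\le1$ and $\psi=1$ on $B_{1/4}$. Let $K=K(n,V)$ be the constant determined in Step 5 below. For a ball $B=B(y,\lambda)$ with $\lambda\le Ks_j$, put $\psi_B=\lambda^2\psi((\pi-y)/\lambda)$. This is a smooth function on all of $M$. We have
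\[
WH(v)=\Delta v-\nabla^2v(Z,Z)-\la\nabla f,\nabla v\ra,
\]
with $W$ and $Z$ those of $v$. So by \eqref{eq:D2} there are constants $b_0\ge1$ and $C$ such that, for every real number $a$,
\begin{equation}\label{eq:barrier}
W|H(a\psi_B)|\le|a|(b-1),\qquad\text{where } b=b_0+Cs_j\sqrt{1+Q}.
\end{equation}
Fix a constant $\kappa_1>0$ with $2\kappa_1b\le\kappa\sqrt{1+Q}$.

A \emph{source} for $B$ is a smooth function $F$ supported in $\pi^{-1}(B)$ with $|F|\le1$. A \emph{solution} for $F$ is a smooth $u$ on $\pi^{-1}(B)$ such that, for some $t\in(0,\lambda^2/j]$,
\begin{equation}\label{eq:poisson}
W(H(u)-u)=-\kappa_1F+\frac{b\,u}{\psi_B+t},\qquad|u|\le\kappa_1(\psi_B+t).
\end{equation}
The \emph{cost} of $F$ is the infimum of
\[
\frac1{|B|}\int_{X_B}\big(|\nabla w|^2+w^2|\nabla^2u|^2\big)dy .
\]
The infimum is over all solutions $u$, and all Lipschitz $w:M\to[0,1]$ which vanish where $|\nabla u|>1$ and satisfy $|X_B\cap\{w<1\}|\le|B|/2$. It is $\infty$ if there are none. The cost of $B$ is the supremum of the costs of its sources.

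\begin{prop}\label{prop:double}
Let $y_j\in Y$ and $\rho_j\le s_j$. Suppose that $B(y_j,\rho_j)$ is $\frac1{10}$-split and that the cost of $B(y_j,K\rho_j)$ is bounded. Then $B(y_j,2\rho_j)$ is $\delta_j$-split for some $\delta_j\to0$.
\end{prop}

\begin{proof}
Put $\lambda=K\rho_j\to0$ and replace $\pi$ by $(\pi-y_j)/\lambda$, so that $B(y_j,\lambda)$ becomes $B_1$. In this proof $y$, $\partial$ and $dy$ refer to the new coordinates, and functions of $y$ are identified with their pullbacks. Let $h^{ab}$ denote the inverse of $h$ in the old coordinates. It is uniformly elliptic, with constants depending only on $n$ and $V$. By \eqref{eq:Y},
\begin{equation}\label{eq:blowup}
\int_{X_{B_1}}(1+Q)\,dy\le C,\qquad\int_{X_{B_1}}\big(|\partial\varphi|^2+|\partial h^{ab}|^2\big)dy\le C\lambda^2 .
\end{equation}

\emph{Step 1: Integrality.} Suppose that $E\subset X_{B_1}$ is open and that its boundary in $\pi^{-1}(B_1)$ has area tending to $0$. Then $\pi_*1_E$ is integer valued and its total variation tends to $0$. By the Poincar\'e inequality it converges in $L^1(B_1)$ to a constant integer. In particular, $E$ is null if $|E|\le|B_1|/2$.

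Choosing level sets by the coarea formula, we conclude from \eqref{eq:Y} that $\{a<\varphi<1-a\}$ is null for every $a>0$. In the same way, if $w$ is as in the definition of cost and $\int|\partial w|^2dy\to0$, then $w\to1$ in measure on $\{\varphi>1/2\}$.

\emph{Step 2: A limit Sobolev space.} Let
\[
\Sigma=\{\varphi>1/2\}\cap\pi^{-1}(B_{1/2}),\qquad\vartheta=2\varphi-1,\qquad d\nu=\vartheta^2dy .
\]
By Step 1, $\vartheta\to1$ in measure on $\Sigma$. The density of $\pi_*\nu$ converges in $L^1$ to a constant.

Let $\cA$ be the algebra of sequences of locally Lipschitz functions $v$ on $\Sigma$ for which $\sup|v|$ and $\int|\partial v|^2d\nu$ are bounded. Let $\cK$ be the closure of $\cA$ in the ultraproduct of the spaces $L^2(\nu)$. It is a module over $\cA$ and over the bounded measurable functions of $y$. So supports, and norms over smaller balls, make sense in $\cK$. For $v\in\cA$ let $D_av$ be the orthogonal projection of $[\partial_av]$ to $\cK$. Call $v$ \emph{strong} if $[\partial_av]\in\cK$ for all $a$.

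Since $\vartheta$ vanishes on the boundary of $\Sigma$ over $B_{1/2}$ and $\partial\vartheta\to0$ in $L^2$, integration by parts gives
\begin{equation}\label{eq:parts}
\la D_av,\xi\ra=-\la v,D_a\xi\ra
\end{equation}
for $v,\xi\in\cA$ when $\xi$ has compact support in $B_{1/2}$. Such $\xi$ are dense in $\cK$. So $Dv$ depends only on $[v]$, and $D$ is closable. Let $\cW$ be the domain of its closure. For a ball $B$, let $\cW_c(B)$ consist of the elements of $\cW$ with compact support in $B$, and define $\cW_{\rm loc}(B)$ by means of cutoffs. Formula \eqref{eq:parts}, and the product rule with smooth functions of $y$, extend to $\cW$. By \eqref{eq:blowup}, multiplication by $h^{ab}$ preserves $\cW$ and commutes with $D$. Put
\[
\cE(v,\xi)=\la h^{ab}D_av,D_b\xi\ra .
\]

If $z\in\cA$ has compact support and $\xi\in\cA$, then
\[
\int(\partial_az\,\partial_b\xi-\partial_bz\,\partial_a\xi)\,d\nu
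=-\int z\big(\partial_b\xi\,\partial_a\vartheta^2-\partial_a\xi\,\partial_b\vartheta^2\big)dy\to0 .
\]
So for \emph{strong} $z$ with compact support,
\begin{equation}\label{eq:null}
\la D_az,D_b\xi\ra=\la D_bz,D_a\xi\ra\qquad\text{for all }\xi\in\cW .
\end{equation}

\emph{Step 3: Solutions.} We claim that for each $F\in\cA$ there are a strong $v\in\cW_c(B_{1/2})$ with $D_av\in\cW$, and an element $q$ of the ultraproduct, such that
\begin{equation}\label{eq:limit}
\cE(v,\xi)+b_0\la v,\xi\ra+\la q,\xi\ra=\la F,\xi\ra\quad\text{for all }\xi\in\cW_c(B_{1/2}),
\end{equation}
where $q$ vanishes over $B_{1/4}$ and $\la q,v\ra\ge0$.

After scaling and approximation we may assume that $F$ is a source. Take $u$ and $w$ for which the integral defining the cost is bounded. Put $v=u/(\kappa_1\lambda^2)$ and $t'=t/\lambda^2\to0$. Then $|v|\le\psi+t'$, and \eqref{eq:poisson} becomes
\begin{equation}\label{eq:rescaled}
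\partial_a\Big(\frac{h^{ab}\partial_bv}W\Big)+O\big(\lambda\sqrt{1+Q}\,|\partial v|\big)=\lambda^2v+\frac1W\Big(\frac{b\,v}{\psi+t'}-F\Big).
\end{equation}
Where $w>0$ we have $|\partial v|\le C/\lambda$, and hence $|\partial^2v|\le C(|\nabla^2u|+\sqrt{1+Q})$. Also $\int|\partial w|^2dy\le C\lambda^2$. Therefore
\begin{equation}\label{eq:L2}
w|\partial^2v|,\quad|\partial w||\partial v|,\quad w|\partial\varphi||\partial v|\quad\text{are bounded in }L^2(X_{B_1}).
\end{equation}
Let $\zeta\in C_c^\infty(B_1)$ equal $1$ on $B_{1/2}$, and put $I=\int(\zeta\varphi w\,\partial_av)^4dy$. Integrate one factor $\partial_av$ by parts. Since $|v|\le2$, \eqref{eq:L2} gives $I\le CI^{1/2}+CI^{3/4}$. So $p_a=w\,\partial_av$ is bounded in $L^4(\Sigma)$, and by \eqref{eq:L2} its gradient is bounded in $L^2$.

The truncations of $p_a$ lie in $\cA$, have uniformly bounded derivatives $D$, and converge to $[p_a]$. Hence $[p_a]\in\cW$. By Step 1 we have $[wv]=[v]$, and $[\partial_a(wv)]=[p_a]$. So $[v]$ is strong and $D_av=[p_a]$.

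Now multiply \eqref{eq:rescaled} by $w^2\xi\vartheta^2$, where $\xi\in\cA$ has compact support, and integrate by parts. The terms containing $\partial w$, $\partial\vartheta$ or $\lambda$ tend to $0$. On $\Sigma$ the functions $w$ and $W$ tend to $1$ in measure, so $wp_a/W-p_a\to0$ in $L^2$ by the $L^4$ bound. Also $b\to b_0$ in $L^2$. We obtain \eqref{eq:limit} with $q=b_0[v/(\psi+t')-v]$, and this $q$ has the two stated properties.

\emph{Step 4: Regularity.} Let $z\in\cW_c(B_{1/4})$, and write $\la\cdot,\cdot\ra_1=\cE+b_0\la\cdot,\cdot\ra$. If $v$ comes from $F$ as in Step 3, then testing \eqref{eq:limit} with $v-z$ gives
\begin{equation}\label{eq:approx}
\|v-z\|_1^2\le\la F,v-z\ra-\la z,v-z\ra_1 .
\end{equation}
The functionals $\la F,\cdot\ra$ with $F\in\cA$ separate the points of $\cW$, so they are dense in its dual. Hence $z$ is a limit in $\cW$ of strong elements with compact support, and \eqref{eq:null} holds for every $z\in\cW_c(B_{1/4})$.

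If in addition $Dz\in\cW$, then \eqref{eq:parts} and \eqref{eq:null} give $D_aD_bz=D_bD_az$ and
\begin{equation}\label{eq:CZ}
\|h^{ab}D_aD_bz\|^2=\big\la D_c(h^{ab}D_bz),D_a(h^{cd}D_dz)\big\ra\ge C^{-1}\|D^2z\|^2 .
\end{equation}

Write $\cL z=G$ to mean that $\cE(z,\xi)=\la G,\xi\ra$ for all compactly supported $\xi\in\cW$. Suppose that $z\in\cW_c(B_{1/4})$ and $\cL z=G\in\cK$. Choose $F_i\in\cA$ converging to $G+b_0z$. By \eqref{eq:approx} the corresponding $v_i$ converge to $z$ in $\cW$, and $\cL v_i=F_i-b_0v_i$ over $B_{1/4}$. Apply \eqref{eq:CZ} to $\zeta v_i$, where $\zeta\in C_c^\infty(B_{1/4})$ equals $1$ on the support of $z$. It shows that $D^2(\zeta v_i)$ is bounded, so $Dz\in\cW$. By cutting off we conclude that, over $B_{1/4}$,
\[
v\in\cW_{\rm loc},\ \ \cL v\in\cK_{\rm loc}\quad\Longrightarrow\quad Dv\in\cW_{\rm loc}.
\]
For such $v$ and $\xi\in\cW_c(B_{1/4})$, symmetry of $D^2v$ and \eqref{eq:null} give
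\[
\cE(D_cv,\xi)=\la D_cD_av,D_b(h^{ab}\xi)\ra=\la D_bD_av,D_c(h^{ab}\xi)\ra=-\la\cL v,D_c\xi\ra .
\]
Thus $\cL D_cv=D_c\cL v$ whenever $\cL v\in\cW_{\rm loc}$.

\emph{Step 5: Taylor series.} The form $\cE$ on the closure of $\cW_c(B_{1/4})$ defines a self-adjoint operator on the part of $\cK$ over $B_{1/4}$. Let $v$ lie in its spectral subspace for a bounded interval $[0,\Lambda]$. Such $v$ are dense, and $\|\cL^lv\|\le\Lambda^l\|v\|$. By Step 4, all derivatives $D^\beta\cL^lv$ exist locally. The Caccioppoli inequality reads
\[
\|Dz\|_{B_a}\le C\big(d^{-1}\|z\|_{B_{a+d}}+d\|\cL z\|_{B_{a+d}}\big),\qquad C=C(n,V).
\]
Applying it $m=|\beta|$ times with $d=1/(10m)$ gives
\[
\|D^\beta v\|_{B_{1/8}}\le C^m(d^{-1}+d\Lambda)^m\|v\|\le e^\Lambda C_1^{m}\beta!\,\|v\|,\qquad C_1=C_1(n,V).
\]
So there is $c=c(n,V)\le1/8$ such that the series
\[
z_\beta=\sum_{\beta'}\frac{(-y)^{\beta'}}{\beta'!}D^{\beta+\beta'}v
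\]
converge over $B_c$ and may be differentiated term by term. The differentiated series telescopes, so $Dz_\beta=0$. Decreasing $c$ if necessary and rearranging an absolutely convergent double series, we also get $v=\sum_\beta y^\beta z_\beta/\beta!$ over $B_c$.

We have shown that, over $B_c$, the space $\cK$ is the closed span of the products of polynomials in $y$ with elements $z\in\cW_{\rm loc}(B_c)$ satisfying $Dz=0$. We set $K=4/c$. The two balls in the proposition are then $B_{c/4}$ and $B_{c/2}$.

\emph{Step 6: The sheets.} We work over $B_{c/2}$. Call a sequence of measurable sets $E\subset\Sigma$ a \emph{packet} if $[1_E]=[e]$ for some locally Lipschitz $e$ with values in $[0,1]$ and $\int|\partial e|^2d\nu\to0$. Modulo null sets the packets form a Boolean algebra. By the Poincar\'e inequality for $\pi_*(\vartheta^2e)$, the integer valued function $\pi_*1_E$ converges in $L^1$ to a constant integer. This integer is positive unless $E$ is null, and $|\Sigma|$ is bounded. So the algebra is finite. Let $E_1,\dots,E_s$ be its atoms, and let $\theta_1,\dots,\theta_s\ge1$ be their integers.

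Suppose $Dz=0$ over $B_c$. Cut $z$ off, approximate it by strong elements as in Step 4, and take a diagonal sequence. This represents $z$ over $B_{c/2}$ by functions with $\int|\partial z|^2d\nu\to0$. If $a$ is not an atom of the limiting distribution of $z$, then $\{z>a\}$ is a packet: use $e=\{(z-a)/a_j\}_{01}$, with $a_j\to0$ slowly. It follows that $z$ is constant on each $E_i$. By Step 5, every element of $\cK$ has the form $\sum_iG_i(y)1_{E_i}$ over $B_{c/2}$, with $G_i\in L^2$.

Let $e_1,\dots,e_m$ be the functions showing that $B_{c/4}$ is $\frac1{10}$-split. Their number is at most $\Lambda_1+1$, and they lie in $\cA$ after multiplication by cutoffs. So $[e_l]=\sum_iG_{li}1_{E_i}$ over $B_{c/4}$, with $G_{li}\ge0$ and $\sum_lG_{li}\le1$. Outside $\Sigma$ we have $e_l\le\varphi\to0$ in $L^1$, by Step 1. Passing to the limit in the definition of splitting, we find a point $y$ at which
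\[
\sum_i\theta_i\Big(1-\sum_lG_{li}^2\Big)+\sum_l\Big|\sum_i\theta_iG_{li}-1\Big|\le\frac1{10}.
\]
For each $i$, the first sum provides an $l$ with $G_{li}\ge9/10$. The second sum then gives $\theta_i\le11/9$. Hence every $\theta_i$ equals $1$.

Finally, let $e_i'$ represent the packet $E_i$ as in the definition. The functions $(\vartheta-1/j)_+\,e_i'/\max(1,\sum_{i'}e'_{i'})$, extended by zero, show that $B_{c/2}$ is $\delta_j$-split with $\delta_j\to0$.
\end{proof}

\begin{prop}\label{prop:split}
For each $\delta\in(0,\frac1{10}]$, the set $Y'$ of those $y\in Y$ for which $B(y,s_j)$ is not $\delta$-split has outer measure at most $C(n,V)\eta+o(1)$.
\end{prop}

\begin{proof}
The set $Y'$ is bounded, and we may assume it is nonempty. For $y\in Y'$ choose $\rho(y)\le s_j/2$ so that $B(y,\rho(y))$ is $\delta$-split and $B(y,2\rho(y))$ is not. By Proposition~\ref{prop:double}, the infimum over $y\in Y'$ of the cost of $B(y,K\rho(y))$ tends to infinity.

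By the Vitali covering lemma, choose finitely many disjoint balls $B$ of this form, of total measure at least $6^{-n}$ times the outer measure of $Y'$. For each of them choose a source $F_B$ of cost at least $\Lambda_j'$, where $\Lambda_j'\to\infty$. Let $t$ be $1/j$ times the least squared radius, and put $\Psi=t+\sum\psi_B$. By Lemma~\ref{lem:exist} we can solve
\[
W(H(u)-u)=-\kappa_1\sum F_B+\frac{b\,u}{\Psi}
\]
on $M$. By \eqref{eq:barrier} the functions $\pm\kappa_1\Psi$ are barriers, so $|u|\le\kappa_1\Psi$. Thus $u$ is a solution for each $F_B$, and it satisfies \eqref{eq:admissible}.

Let $w$ be given by Proposition~\ref{prop:hessian}(c). The balls with $|X_B\cap\{w<1\}|>|B|/2$ have total measure at most $C(n,V)\eta+o(1)$. Each of the other balls contributes at least $\Lambda_j'|B|$ to the bounded integral $\int_X(|\nabla w|^2+w^2|\nabla^2u|^2)dy$. So their total measure tends to $0$.
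\end{proof}

\subsection{From Separated Sheets to Euclidean Balls}

\begin{proof}[Proof of Theorem~\ref{thm:local}]
We may assume that $\varepsilon$ is small. Take $s_j=C_2r_j$, with $C_2=C_2(n,V)$ to be chosen below. Fix $\eta$ so small that, by Propositions~\ref{prop:hessian}(b) and~\ref{prop:split}, for every $\delta$ the part of $\{\varphi=1\}$ over some Borel subset of $Y\setminus Y'$ has volume at least $c_2/4$. Choose a maximal $s_j$-separated set in $(Y\setminus Y')\cap\pi(M)$. The balls of radius $s_j$ about its points can be divided into $5^n$ disjoint families. For one of these families,
\begin{equation}\label{eq:family}
\sum_B\vol\big(X_B\cap\{\varphi=1\}\big)\ge5^{-n}c_2/4,\qquad\sum_B|B|\le C(n,V).
\end{equation}

Fix a ball $B$ of this family, rescale the coordinates so that it has radius $1$, and let $e$ be one of the at most $\Lambda_1+1$ functions $e_l$. Below, $o(1)$ denotes a quantity which tends to $0$, uniformly in $B$ and $l$, as first $j\to\omega$ and then $\delta\to0$. Let $G$ be the matrix of $g$ in the unscaled coordinates. By \eqref{eq:Y} and the definition of splitting,
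\[
\int_{X_B}\big(|\partial G|+|\partial e|+e-e^2\big)dy+\int_B|\pi_*e-1|\,dy=o(1).
\]
By the Poincar\'e inequality, $\pi_*(eG)$ is within $o(1)$ in $L^1$ of a constant matrix $G_0$. Also $\pi_*1_{\{e>1/2\}}$ is within $o(1)$ of $1$, so only a part of $\{e>1/2\}$ of measure $o(1)$ lies over points with more than one preimage in that set. Hence $\int_{\{e>1/2\}}|G-G_0|\,dy=o(1)$, and $G_0$ is comparable to the identity.

Let $\varepsilon'>0$ be small in terms of $\varepsilon$, $n$ and $V$. By the coarea formula there are $a\in(\frac12,\frac34)$ and $a'\in(\frac{\varepsilon'}2,\varepsilon')$ such that
\[
U'=\{e>a,\ |G-G_0|<a'\}
\]
has boundary of area $o(1)$ over $B$. The function $\pi_*1_{U'}$ is locally constant on the open set $B\setminus\pi(\partial U')$. Let $O$ be the part of this set where it equals $1$, and put $U_l=U'\cap\pi^{-1}(O)$. Then $\pi:U_l\to O$ is a diffeomorphism. Since $B\cap\partial O\subset\pi(\partial U')$, we have
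\[
|B\setminus O|+\mathcal H^{n-1}(B\cap\partial O)=o(1).
\]
The sets $U_l$ are disjoint, because $e_l>1/2$ on $U_l$. They cover $X_B\cap\{\varphi=1\}$ up to measure $o(1)$.

Return to the unscaled coordinates. The map $G_0^{1/2}\pi$ embeds $U_l$ into an ellipsoid, and satisfies the metric bound in the definition of an $\varepsilon$-Euclidean ball. For a suitable $C_2$, all semiaxes of the ellipsoid are at least $2r_j$. It then contains disjoint balls of radius $r_j$ which fill at least $4^{-n}$ of its volume. When $\delta$ is small, their preimages in $U_l$ are $\varepsilon$-Euclidean balls of radius $r_j$. They lie in $X$, and hence in the $1$-neighborhood of $\Omega$. Summing over $l$ and $B$ and using \eqref{eq:family}, their total volume is at least $20^{-n}c_2/8$.
\end{proof}

\subsection{Proof of the Main Theorems}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
Let $F:M\to N$ be the given map. Fix $R=100n$ and a smooth, compactly supported, $\frac12$-Lipschitz map $\Xi:\R^n\to\R^n$ with $\Xi(x)=x/4$ on $B_R$. For $p\in N$ and small $s>0$, let $\Phi$ be a smoothing of $\Xi(s^{-1}\exp_p^{-1}\circ F)$, extended by zero, and let $\Omega=F^{-1}(B(p,Rs))$. Then $(\Phi,\Omega)$ has size $14$ for the metric $s^{-2}g$. Theorem~\ref{thm:local} therefore gives the following.

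\smallskip
$(*)$ For all sufficiently small $r$, depending only on $n,V,s,\varepsilon$, the set $F^{-1}(B(p,(R+1)s))$ contains disjoint $\varepsilon$-Euclidean balls of radius $r$ and of total volume at least $c(n)s^n$.
\smallskip

This proves (1). Suppose that (2) fails for $r_0=1/j$ and $F_j:M_j\to N$. Choose a small $\varepsilon'\le\varepsilon$ with $(1+\varepsilon')^{2n}(\vol(N)-\varepsilon)<\vol(N)$. Consider sequences $\mathcal U$ of subsets of $M_j$, each a union of a bounded number of $\varepsilon'$-Euclidean balls whose radii are bounded above and away from $0$. Let $\nu_{\mathcal U}$ be the weak limit of $(F_j)_*(\vol|_{\mathcal U})$.

These measures are directed upward and have mass at most $\vol(N)-\varepsilon$. So their supremum $\nu$ is the limit of an increasing sequence of them. By $(*)$, $\nu(\overline B(p,(R+1)s))\ge c(n)s^n$ for all $p$ and all small $s$. Hence the absolutely continuous part of $\nu$ has positive density almost everywhere. To reach a contradiction it suffices to show that each $\nu_{\mathcal U}$ is carried by a set of volume at most $(1+\varepsilon')^{2n}\nu_{\mathcal U}(N)$.

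Embed $N$ isometrically in a Euclidean space. The balls of $\mathcal U$ have uniformly bounded perimeter in $M_j$, because the boundaries of their images in the charts have bounded $\mathcal H^{n-1}$ measure. Remove from each ball the preceding ones. In its chart $\pi_j$, what remains is a set $O_j$ of bounded perimeter. The maps $1_{O_j}\,F_j\circ\pi_j^{-1}$ are uniformly bounded and lie in $SBV$. Their jump sets have bounded area, and their approximate differentials have operator norm at most $1+\varepsilon'$.

By Ambrosio's compactness theorem \cite[Theorems 4.7 and 4.8]{AFP}, the sets converge in $L^1$ to a set $O$, and the maps converge in $L^1$ to a map $F_\infty$ with the same bound on its approximate differential. By the area formula, $F_\infty$ takes a subset of full measure in $O$ into a set of volume at most $(1+\varepsilon')^n|O|$. The contribution of this piece to $\nu_{\mathcal U}$ is carried by that set, and has mass at least $(1+\varepsilon')^{-n}|O|$. Adding the pieces finishes the proof.
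\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:fixed}]
Choose $a\in(0,1)$ with $\vol(M,ag_0)\ge\vol(M,g_0)-\varepsilon/2$. For large $j$ the identity map $(M,g_j)\to(M,ag_0)$ is $1$-Lipschitz. Apply Theorem~\ref{thm:main}(2) with $\varepsilon/2$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:blowup}]
For each integer $i$ and all large $j$, apply Theorem~\ref{thm:main}(1) with $\varepsilon=i^{-n-1}$ and $r=i/\lambda_j$. Then let $i=R_j$ tend to infinity slowly enough.
\end{proof}

\end{document}
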